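\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\cx}{cx}
\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\sEnd}{\underline{\End}}
\newcommand{\tExt}{\widehat{\Ext}{}}
\newcommand{\pA}{{}^{\perp}\!A}
\newcommand{\Dsg}{D_{\mathrm{sg}}(A)}

\begin{document}

\title{Carlson Modules and Homological Conjectures for Tame Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

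\begin{abstract}
We prove the Auslander--Reiten, strong Nakayama and Gorenstein symmetry conjectures for all tame finite dimensional algebras over an algebraically closed field. We also prove Rickard's criterion, that a self-injective algebra with a module of complexity at least three is wild, without any finite generation hypothesis.
\end{abstract}

\maketitle

Let $A$ be a finite dimensional algebra over an algebraically closed field $k$, and let $M$ be a finitely generated $A$-module. The \emph{Auslander--Reiten conjecture} \cite{AR1} says that $M$ is projective if $\Ext^n(M,M\oplus A)=0$ for all $n\ge 1$. It contains the two conjectures of H. Tachikawa \cite{T}. The \emph{strong Nakayama conjecture} \cite{CF} says that $M=0$ if $\Ext^n(M,A)=0$ for all $n\ge 0$. It implies the conjecture of T. Nakayama \cite{N} that an algebra of infinite dominant dimension is self-injective. The \emph{Gorenstein symmetry conjecture} (see \cite{AR2}) says that if $A$ has finite injective dimension on one side, then it does on the other.

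The usual approach to the last two conjectures is to show that the finitistic dimensions of $A$ are finite. K. Igusa and G. Todorov \cite{IT} did this for algebras of representation dimension at most three, which include the special biserial algebras by \cite{EHIS}. However, an algebra of infinite finitistic dimension has recently been announced \cite{O}. The Auslander--Reiten conjecture is known for algebras of finite representation type \cite{AR1}, for group algebras \cite{Schu}, and for algebras satisfying Auslander's condition \cite{CH}. After finite type, the natural class to consider is that of the tame algebras. As far as we know, the three conjectures have been verified only for particular families of these.

A second problem about tame algebras concerns the growth of resolutions. J. Rickard stated in \cite{R} that a self-injective algebra having a module of complexity at least three is wild, but a gap was later found in the proof (see \cite{BS}, \cite{FW}). R. Farnsteiner \cite{F} recovered the statement for blocks of finite group schemes by means of support varieties. P. Bergh and \O. Solberg \cite{BS}, and J. Feldvoss and S. Witherspoon \cite{FW}, extended his argument to self-injective algebras whose cohomology is suitably finitely generated. That hypothesis fails for some tame self-injective algebras, and to our knowledge the general statement has remained open.

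In related work, P. Sobaje \cite{So} showed that support data for a block $B$ of a finite group scheme can be read from the algebra $B$ alone. He shows that the variety of the sum $T$ of the simple $B$-modules is the variety of $B$ under the adjoint action, so that its dimension is an invariant of $B$. He then separates its points by the Carlson modules $L_\zeta\otimes T$, which lie in $B$ up to projective summands. These modules are extensions of one syzygy of $T$ by another, and in this form they make sense with no group present. We will use such extensions over an arbitrary algebra, allowing $\zeta$ to be a matrix of cohomology classes. There is no longer a variety to tell the resulting modules apart, so we count the parameters on which they depend.

The first section fixes notation. In Section 2 we carry out the count, and obtain in Theorem \ref{ineq} two inequalities which hold over every tame algebra. In Section 3 we apply them to the sum of the simple modules. Theorem \ref{growth} shows that over a tame algebra every module $M$ with $\Ext^{\ge 1}(M,A)=0$ has complexity at most two, which gives Rickard's criterion. For simple modules over a tame self-injective algebra we prove the sharp bound $\dim\Ext^n(S,S')\le n+1$.

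In Section 4 we suppose that the Tate cohomology ring of such a module $M$ vanishes in all large positive or all large negative degrees. We show that tameness forces the other half of the ring to be finite over a polynomial ring in one variable, and that the corresponding Carlson module has bounded Betti numbers. Its syzygies then lie in finitely many module varieties. In Section 5 we use this to prove the three conjectures for all tame algebras, in Theorems \ref{AR}, \ref{SN} and \ref{GS}.

\subsection*{Acknowledgements}
Several of our tools are borrowed. The modules $L_\zeta$ are due to J. Carlson \cite{C}, and their use inside a block goes back to \cite{F}. Comparing a quadratic number of parameters with the linear number allowed by tameness is the method by which J. A. de la Pe\~na \cite{P} treated the Tits form. Lowering complexity by passing to the cone of a self-extension is the idea behind Bergh's modules of reducible complexity \cite{B}. Lemma \ref{bounded} is a standard observation (compare \cite{Scho}), and Lemma \ref{open} is a variant of results of W. Crawley-Boevey and J. Schr\"oer \cite{CBS}.

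\section{Notation and Recollections}

The field $k$ is algebraically closed, of any characteristic. Modules over $A$ are finite dimensional left modules, and $J$ is the radical of $A$. We write $\hom$ and $\ext^n$ for the dimensions of $\Hom$ and $\Ext^n$. The quotient of $\Hom(X,Y)$ by the maps which factor through a projective module is $\sHom(X,Y)$, and we set
$$e(X)=\dim\sEnd(X).$$
For $\xi\in\Ext^1(Z,Y)$, the pushout along $g:Y\to Y'$ is written $g\xi$, and the pullback along $h:Z'\to Z$ is written $\xi h$. The latter depends only on the class of $h$ in $\sHom(Z',Z)$.

Let $T$ be the direct sum of the $r$ non-isomorphic simple modules. The $n$-th term of the minimal projective resolution of $X$ is $P_n(X)$, and the $n$-th syzygy is $\Omega^nX$. The \emph{Betti number} $b_n(X)=\ext^n(X,T)$ is the number of indecomposable summands of $P_n(X)$. The \emph{complexity} $\cx X$ is the least integer $c\ge 0$ with $b_n(X)=O(n^{c-1})$, or $\infty$ if there is none.

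\bigskip
Let $\pA$ be the class of modules $X$ with $\Ext^n(X,A)=0$ for all $n\ge 1$. It is closed under extensions and syzygies, and contains every module if $A$ is self-injective. If $X\in\pA$, then $\Omega X$ has no non-zero projective summand. Indeed, the projection onto such a summand would extend to $P_0(X)$, which is impossible since $\Omega X\subseteq JP_0(X)$.

The singularity category $\Dsg$ is the quotient of the bounded derived category by the perfect complexes. In it, short exact sequences give triangles and $\Omega X\cong X[-1]$. We set $\tExt^n(X,Y)=\Hom_{\Dsg}(X,Y[n])$ for $n\in\mathbb Z$. By \cite{KV}, $\tExt^0(X,Y)$ is the direct limit of the spaces $\sHom(\Omega^sX,\Omega^sY)$. When $X\in\pA$ the maps in this system are bijective, and
\begin{equation}\label{tate}
\tExt^0(X,Y)=\sHom(X,Y),\qquad \tExt^n(X,Y)=\Ext^n(X,Y)\quad(n\ge 1).
\end{equation}
In particular, for $X\in\pA$ we have $e(\Omega X)=e(X)$, and $X$ is zero in $\Dsg$ only if it is projective.

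\bigskip
Let $\Rep_d(A)$ be the affine variety of algebra maps $A\to\Mat_d(k)$. Its $\mathrm{GL}_d$-orbits are the isomorphism classes of modules of dimension $d$. By Voigt's lemma (see \cite{G}), the orbit of $X$ is open if $\Ext^1(X,X)=0$.

\begin{lemma}\label{bounded}
Among modules of bounded dimension, the finite projective dimensions are bounded, and so are the finite injective dimensions.
\end{lemma}

\begin{proof}
The bar resolution shows that $\ext^{n+1}(-,T)$ is upper semicontinuous on $\Rep_d(A)$. Thus the modules of projective dimension at most $n$ form an open set. This ascending chain of open sets is eventually constant. The second statement is dual.
\end{proof}

The algebra $A$ is \emph{tame} if for each $d$ there are finitely many $A$-$k[t]$-bimodules $F$, free of finite rank over $k[t]$, such that all but finitely many indecomposable modules of dimension $d$ are isomorphic to some $F/F(t-\lambda)$ with $\lambda\in k$. We count algebras of finite representation type as tame. If $A$ is tame then so is $A^{op}$, by duality. By Drozd's theorem \cite{D}, an algebra which is not tame is wild.

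We will need one result from ring theory.

\begin{thm}\label{SSW}\cite{SSW}
Let $R$ be a finitely generated $k$-algebra of Gelfand--Kirillov dimension one. Then the prime radical $N$ of $R$ is nilpotent, and $R/N$ is a finite module over its center.
\end{thm}

\section{The Modules $E_\xi$}

A class $\xi\in\Ext^1(Z,Y)$ is represented by an exact sequence
$$0\to Y\xrightarrow{\ \iota\ }E_\xi\xrightarrow{\ \pi\ }Z\to 0.$$
The first order change in $E_\xi$ as $\xi$ varies is measured by the linear map
$$\theta_\xi:\Ext^1(Z,Y)\to\Ext^1(E_\xi,E_\xi),\qquad \eta\mapsto\iota\eta\pi.$$

\begin{defn}
Let $\omega\in\Ext^1(Y,\Omega Y)$ be the class of the projective cover of $Y$. The \emph{Carlson module} of $f\in\sHom(X,Y)$ is $L_f=E_{\omega f}$, so that there is an exact sequence
$$0\to\Omega Y\to L_f\to X\to 0.$$
\end{defn}

In $\Dsg$, the object $L_f[1]$ is a cone of $f$. Suppose that $A$ is a block of a finite group scheme $G$, that $\zeta\in\mathrm H^n(G,k)$, and that $f=\zeta\otimes 1:\Omega^nT\to T$. Then $L_f$ is, up to projective summands, the module $L_\zeta\otimes T$ used in \cite[4.4]{So}.

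Our first two lemmas bound the rank of $\theta_\xi$ from above and from below.

\begin{lemma}\label{parameters}
Let $A$ be tame, and let $V$ be a subspace of $\Ext^1(Z,Y)$. Then there is some $\xi\in V$ with $\dim\theta_\xi(V)\le\dim Y+\dim Z$.
\end{lemma}

\begin{proof}
Put $d=\dim Y+\dim Z$, and let $s$ be the minimum of $\dim\theta_\xi(V)$ over $\xi\in V$. Recall that $\Ext^1(Z,Y)$ is the space of derivations $A\to\Hom_k(Z,Y)$ modulo inner derivations. Let $L$ be the space of derivations whose class lies in $V$. The assignment
$$c\mapsto\rho_c=\begin{pmatrix}\rho_Y&c\\0&\rho_Z\end{pmatrix}$$
identifies $L$ with an affine subspace of $\Hom_k(A,\Mat_d(k))$ contained in $\Rep_d(A)$. If $c$ has class $\xi$, then $\rho_c$ affords $E_\xi$.

The orbit $\mathcal O$ of $\rho_c$ is smooth of dimension $d^2-\dim\End(E_\xi)$. Its tangent space at $\rho_c$ contains the inner derivations $A\to\End_k(E_\xi)$, and by comparing dimensions it consists of them. For $c'\in L$ of class $\eta$, the derivation $\left(\begin{smallmatrix}0&c'\\0&0\end{smallmatrix}\right)$ has class $\theta_\xi(\eta)$. So the tangent space of $L\cap\mathcal O$ at $c$ has codimension at least $s$ in $L$. Thus every orbit meets $L$ in a set of dimension at most $\dim L-s$.

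A module of dimension $d$ has at most $d$ indecomposable summands. Add the constant bimodules $X\otimes k[t]$ to those in the definition of tameness, for the finitely many exceptional $X$ of dimension at most $d$, and take direct sums with independent parameters. We obtain finitely many morphisms $\varphi_i:\mathbb A^{m_i}\to\Rep_d(A)$, with $m_i\le d$, whose images together meet every orbit. The set
$$W_i=\{(c,x)\in L\times\mathbb A^{m_i}\mid \rho_c\cong\varphi_i(x)\}$$
is constructible, being the image of a closed subset of $L\times\mathbb A^{m_i}\times\mathrm{GL}_d$. Projecting to $\mathbb A^{m_i}$ shows that $\dim W_i\le d+\dim L-s$. The projections of the $W_i$ to $L$ cover $L$, and so $s\le d$.
\end{proof}

\begin{lemma}\label{kernel}
For any $A$ and any $\xi\in\Ext^1(Z,Y)$, the space $\End(Y)\xi+\xi\End(Z)$ is contained in $\ker\theta_\xi$. Its codimension there is at most the codimension of $\pi\End(E_\xi)\iota$ in $\Hom(Y,Z)$.
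\end{lemma}

\begin{proof}
The containment holds because $\iota\xi=0$ and $\xi\pi=0$. Write $E=E_\xi$, and let $K$ be the space of pairs $(\eta,\psi)\in\Ext^1(Z,Y)\times\Hom(E,Z)$ with $\eta\pi=\xi\psi$. The exact sequence
$$\Hom(E,Z)\to\Ext^1(E,Y)\to\Ext^1(E,E)$$
shows that $K$ projects onto $\ker\theta_\xi$. Consider the linear map from $K$ to $\Hom(Y,Z)/\pi\End(E)\iota$ which sends $(\eta,\psi)$ to the class of $\psi\iota$. It is enough to show that $\eta\in\End(Y)\xi+\xi\End(Z)$ for every pair in its kernel.

Suppose then that $\psi\iota=\pi g\iota$ with $g\in\End(E)$. We have $\psi-\pi g=h\pi$ for some $h\in\End(Z)$, and so $\eta\pi=\xi\psi=\xi h\pi$. By the exact sequence
$$\End(Y)\to\Ext^1(Z,Y)\to\Ext^1(E,Y),$$
the class $\eta-\xi h$ lies in $\End(Y)\xi$.
\end{proof}

The term $\dim Y+\dim Z$ in Lemma \ref{parameters} is too large to be useful for high syzygies. We remove it by passing to matrices. For a subspace $V$ of $\Ext^1(Z,Y)$, let $V_{b,a}\subseteq\Ext^1(Z^a,Y^b)$ be the space of $b\times a$ matrices with entries in $V$.

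\begin{lemma}\label{matrices}
Let $A$ be tame, let $U,V$ be subspaces of $\Ext^1(Z,Y)$ with $U\cap V=0$, and let $y,z,h\ge 0$. Suppose that for all $a,b\ge 1$ and all $\xi\in V_{b,a}$, the image of $\ker\theta_\xi$ modulo $U_{b,a}$ has dimension at most $za^2+hab+yb^2$. Then $\dim V\le h+2\sqrt{yz}$.
\end{lemma}

\begin{proof}
The space $V_{b,a}\cap\ker\theta_\xi$ embeds in this image. Lemma \ref{parameters}, applied to $V_{b,a}$, therefore gives
$$ab\dim V\le za^2+hab+yb^2+a\dim Z+b\dim Y.$$
Replace $(a,b)$ by $(na,nb)$, divide by $n^2ab$, and let $n\to\infty$. We get $\dim V\le h+za/b+yb/a$. The infimum of the right side over all $a,b$ is $h+2\sqrt{yz}$.
\end{proof}

\begin{thm}\label{ineq}
Let $A$ be tame.
\begin{enumerate}
\item For all modules $Y$ and $Z$,
$$\ext^1(Z,Y)\le\hom(Y,Z)+2\sqrt{\hom(Y,Y)\,e(Z)}.$$
\item Suppose that $\Ext^1(Y,A)=0$. Let $V\subseteq\sHom(X,Y)$ be a subspace, and let $\mathcal I\subseteq\sEnd(Y)$ be a subspace of codimension $y$ such that the span $\mathcal IV$ meets $V$ only in $0$. Then
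$$\dim V\le\ext^1(Y,X)+2\sqrt{y\,e(X)}.$$
In particular, $\dim\sHom(X,Y)\le\ext^1(Y,X)+2\sqrt{e(X)e(Y)}$.
\end{enumerate}
\end{thm}

\begin{proof}
For $\xi\in\Ext^1(Z^a,Y^b)$, Lemma \ref{kernel} gives
$$\dim\ker\theta_\xi\le e(Z)a^2+\hom(Y,Z)ab+\hom(Y,Y)b^2.$$
Thus (1) follows from Lemma \ref{matrices} with $U=0$.

For (2), the map $f\mapsto\omega f$ embeds $\sHom(X,Y)$ in $\Ext^1(X,\Omega Y)$. We apply Lemma \ref{matrices} to the subspaces $\omega V$ and $U=\omega\mathcal IV$. Let $f:X^a\to Y^b$ be a matrix with entries in $V$, put $P=P_0(Y^b)$, and let $\xi=\omega f$, where $\omega$ now denotes the class of the cover $P\to Y^b$.

Since $L_f$ is a pullback, there is a map $s:L_f\to P$ such that $s\iota$ is the inclusion of $\Omega Y^b$. Suppose that $\phi:\Omega Y^b\to X^a$ extends to $P$. The extension lifts through $\pi$ to a map $\phi':P\to L_f$, and then $\phi=\pi(\phi's)\iota$. So $\pi\End(L_f)\iota$ contains all maps which extend to $P$, and its codimension is at most $\ext^1(Y,X)ab$.

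Since $\Ext^1(Y^b,P)=0$, each endomorphism $g$ of $\Omega Y^b$ extends to $P$. It thus induces an endomorphism $g'$ of $Y^b$ with $g\omega=\omega g'$. Hence
$$\End(\Omega Y^b)\xi+\xi\End(X^a)\subseteq\omega\bigl(\sEnd(Y^b)f+f\,\sEnd(X^a)\bigr).$$
Matrices in $\sEnd(Y^b)$ with entries in $\mathcal I$ contribute only to $U_{b,a}$. So modulo $U_{b,a}$ this space has dimension at most $yb^2+e(X)a^2$. Lemmas \ref{kernel} and \ref{matrices} now give the inequality. The last statement is the case $\mathcal I=0$.
\end{proof}

\begin{ex}
Over the Kronecker algebra, let $Y$ be indecomposable preprojective of dimension $2m+1$, and let $Z$ be indecomposable preinjective of dimension $2n+1$. Then $\ext^1(Z,Y)=m+n+2$ and $\hom(Y,Z)=m+n$, so that equality holds in (1).
\end{ex}

\section{Complexity and Representation Type}

We will apply Theorem \ref{ineq}(1) with $Y=T$ and $Z=\Omega X$. The term $\hom(T,\Omega X)$ is at most the length of the socle of $P_0(X)$, and this length is $b_0(X)$ when $P_0(X)$ is injective. So we first show that $P_0(X)$ is close to being injective.

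\begin{lemma}\label{cover}
Let $A$ be tame, and let $P$ be an indecomposable projective module which is not injective. There is a constant $c_P$ with the following property. If $X\in\pA$ has no non-zero projective summand, then the multiplicity of $P$ in $P_0(X)$ is at most $c_P\sqrt{e(X)}$.
\end{lemma}

\begin{proof}
Let $\sigma\in\Ext^1(W,P)$ be the class of an injective hull
$$0\to P\xrightarrow{\ j\ }I\xrightarrow{\ q\ }W\to 0.$$
In $H=\Hom(P,X)$ consider the subspaces $H_0=\Hom(P,JX)$ and $H_1=\Hom(I,X)j$. The multiplicity in question is $\dim H/H_0$.

If $g:I\to X$ factors through a projective module, then it lifts to a map $g':I\to P_0(X)$. As $j$ does not split, $g'j$ is not a split monomorphism, and so its image lies in $JP_0(X)$. Thus $gj\in H_0$. Since $\Ext^1(X,I)=0$, Theorem \ref{ineq}(2) gives
$$\dim(H_0+H_1)/H_0\le\dim\sHom(I,X)\le 2\sqrt{e(I)e(X)}.$$

Now choose a complement $H_2$ to $H_0+H_1$ in $H$. The map $H\to\Ext^1(W,X)$ given by $f\mapsto f\sigma$ has kernel $H_1$. Hence $V=H_2\sigma$ and $U=H_0\sigma$ satisfy $U\cap V=0$ and $\dim V=\dim H_2$.

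Let $\xi\in V_{b,a}$. It is a pushout of the sum of $a$ copies of $\sigma$, so there is a map $s:I^a\to E_\xi$ with $\pi s=q^{\oplus a}$. Any $\phi:X^b\to W^a$ lifts to $I^a$, because $\Ext^1(X,P)=0$. This lift extends along $\iota$ to a map $\phi':E_\xi\to I^a$, and then $\phi=\pi(s\phi')\iota$. By Lemma \ref{kernel},
$$\ker\theta_\xi=\End(X^b)\xi+\xi\End(W^a).$$
As $X$ has no non-zero projective summand, an endomorphism of $X$ which factors through a projective module has image in $JX$, and so carries $V$ into $U$.Therefore $\ker\theta_\xi$ has dimension at most $e(X)b^2+e(W)a^2$ modulo $U_{b,a}$. Lemma \ref{matrices} gives $\dim H_2\le 2\sqrt{e(W)e(X)}$, and we may take $c_P=2\sqrt{e(I)}+2\sqrt{e(W)}$.
\end{proof}

\begin{thm}\label{growth}
Let $A$ be tame. There is a constant $c$, depending only on $A$, such that for all $X\in\pA$ and all $n\ge 1$,
$$b_{n+2}(X)\le b_n(X)+c\sqrt{e(X)}.$$
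In particular, every module in $\pA$ has complexity at most two.
\end{thm}

\begin{proof}
Every syzygy of $X$ has stable endomorphism ring of dimension $e(X)$. By Theorem \ref{ineq}(1),
$$b_{n+2}(X)=\ext^1(\Omega^{n+1}X,T)\le\hom(T,P_n(X))+2\sqrt{r\,e(X)}.$$
An indecomposable summand of $P_n(X)$ contributes $1$ to $\hom(T,P_n(X))$ if it is injective, and at most $\dim A$ otherwise. Lemma \ref{cover}, applied to $\Omega^nX$, shows that we may take $c=2\sqrt r+(\dim A)\sum_Pc_P$.
\end{proof}

\begin{cor}\label{rickard}
Suppose that $A$ is self-injective, or more generally that the left module $A$ has finite injective dimension. If some $A$-module has complexity at least three, then $A$ is wild.
\end{cor}

\begin{proof}
Every module has a syzygy in $\pA$, so this follows from Theorem \ref{growth} and Drozd's theorem.
\end{proof}

For simple modules over a self-injective algebra the estimate can be made exact, and a single Ext group can then detect wildness.

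\begin{prop}\label{sharp}
Let $A$ be tame and self-injective. Then $\ext^n(S,S')\le n+1$ for all simple modules $S,S'$ and all $n\ge 0$.
\end{prop}

\begin{proof}
The case $n=0$ is clear. The case $n=1$ is the familiar fact that an algebra whose quiver has three parallel arrows is wild. Let $S''$ be the top of the injective hull of $S'$, so that $\hom(S',P_n(S))=\ext^n(S,S'')$. Since $e(\Omega^{n+1}S)\le 1$, Theorem \ref{ineq}(1) gives
$$\ext^{n+2}(S,S')\le\hom(S',\Omega^{n+1}S)+2\le\ext^n(S,S'')+2,$$
and we finish by induction.
\end{proof}

Equality holds in every degree for the tame algebra $k[x,y]/(x^2,y^2)$.

We end this section by returning to blocks. Let $H$ be a finite dimensional Hopf algebra with antipode $s$. A block $B$ of $H$ is self-injective, and is an $H$-module $B^{ad}$ under the action $x.b=\sum x_{(1)}bs(x_{(2)})$. The next result carries the numerical content of \cite[2.5]{So} over to this setting, where finite generation of cohomology is not known.

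\begin{prop}\label{hopf}
Let $T$ be the sum of the simple $B$-modules. Then $\cx T$ is equal to the complexity of the $H$-module $B^{ad}$, and to that of the bimodule $B$. If $B$ is tame, then these are at most two, and $\dim\mathrm{HH}^n(B)=O(n)$.
\end{prop}

\begin{proof}
By \cite[1.5]{H}, the $n$-th term of the minimal projective bimodule resolution of $B$ has $\ext^n(T,T)$ indecomposable summands. So the bimodule $B$ has complexity $\cx T$. Restriction along $(1\otimes s)\Delta:H\to H\otimes H^{op}$ preserves projective modules \cite[7.1]{PW} and takes $B$ to $B^{ad}$. Hence $\cx B^{ad}\le\cx T$.

For the reverse inequality we use the splitting from the proof of \cite[2.5]{So}. The maps $T\to B^{ad}\otimes T\to T$ given by $v\mapsto 1_B\otimes v$ and $b\otimes v\mapsto bv$ are $H$-linear, with composite the identity. Tensoring a projective resolution of $B^{ad}$ with $T$ gives $\cx T\le\cx B^{ad}$. The last statement follows from Theorem \ref{growth}.
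\end{proof}

\section{Carlson Modules with Bounded Betti Numbers}

Throughout this section $A$ is tame and $M\in\pA$ is not projective. We assume that there are a sign $\epsilon=\pm1$ and an integer $m\ge 1$ such that
\begin{equation}\label{vanish}
\tExt^{-\epsilon n}(M,M)=0\quad\text{for all }n\ge m.
\end{equation}
Note that $M$ cannot then be isomorphic in $\Dsg$ to $M[d]$ for any $d\ne 0$. For this would give $\tExt^{nd}(M,M)\cong\sEnd(M)\ne 0$ for all $n\in\mathbb Z$.

We consider the opposite half of the Tate cohomology ring,
$$R=\bigoplus_{n\ge 0}R_n,\qquad R_n=\tExt^{\epsilon n}(M,M),$$
with product $gf=g[\epsilon n]\circ f$ for $f\in R_n$. Each $R_n$ is finite dimensional by (\ref{tate}).

\begin{lemma}\label{noetherian}
The dimensions of the spaces $R_n$ are bounded, and every graded left ideal of $R$ is finitely generated.
\end{lemma}

\begin{proof}
Write $e=e(M)$. For $s\ge n>m$, put $X=\Omega^sM$ and $Y_n=\Omega^{s-\epsilon n}M$. These modules lie in $\pA$, and (\ref{tate}) and (\ref{vanish}) give
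$$\sHom(X,Y_n)\cong R_n,\qquad \Ext^1(Y_n,X)\cong\tExt^{1-\epsilon n}(M,M)=0.$$
So $\dim R_n\le 2e$ by Theorem \ref{ineq}(2).

Suppose that some graded left ideal is not finitely generated. Its part in degrees below any given bound is finite dimensional, and so does not generate it. For any $l$ we can therefore choose elements $f_j\in R_{n_j}$, $1\le j\le l$, such that
$$n_1>m,\qquad n_{j+1}-n_j>m,\qquad f_j\notin\sum_{i<j}Rf_i.$$
Fix $s\ge n_l$, and put $Y=\bigoplus_jY_{n_j}$. Let $V\subseteq\sHom(X,Y)=\bigoplus_jR_{n_j}$ be the span of the $f_j$, and let
$$\mathcal I=\bigoplus_{i\ne j}\sHom(Y_{n_i},Y_{n_j})\subseteq\sEnd(Y).$$
This subspace has codimension $le$. Its $(i,j)$ summand is $R_{n_j-n_i}$ if $i<j$, and is zero by (\ref{vanish}) if $i>j$. Thus $\mathcal IV$ is the direct sum over $j$ of the parts of degree $n_j$ of the left ideals $\sum_{i<j}Rf_i$, and it meets $V$ only in $0$.

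Since $\Ext^1(Y,X)=0$, Theorem \ref{ineq}(2) gives $l\le 2\sqrt{le\cdot e}$. That is, $l\le 4e^2$, which is false for large $l$.
\end{proof}

\begin{lemma}\label{parameter}
There are $d\ge 1$ and $\zeta\in R_d$ such that left multiplication by $\zeta$ is a bijection $R_n\to R_{n+d}$ for all large $n$.
\end{lemma}

\begin{proof}
If $R$ is finite dimensional, take $d=1$ and $\zeta=0$. Suppose that it is not. The algebra $R$ is generated by $R_0$ together with homogeneous generators of the left ideal $\bigoplus_{n>0}R_n$. By Lemma \ref{noetherian} it is therefore finitely generated, of Gelfand--Kirillov dimension one, and Theorem \ref{SSW} applies.

The prime radical $N$ and the center $Z$ of $R/N$ are stable under the action of $k^\times$ defined by the grading, so both are graded. By the Artin--Tate lemma $Z$ is finitely generated, and its Krull dimension is at most one since its Hilbert function is bounded. So $Z$, and hence $R/N$, is finite over $k[z]$ for some homogeneous $z\in Z$ of degree $d\ge 1$. Lift $z$ to $\zeta\in R_d$.

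Each $N^i/N^{i+1}$ is a finitely generated left $R/N$-module by Lemma \ref{noetherian}, and $N$ is nilpotent. Thus $R$ is a finitely generated graded $k[t]$-module, with $t$ acting as left multiplication by $\zeta$. On any such module $t$ is bijective in large degrees.
\end{proof}

If $\epsilon=-1$ we regard $\zeta$ as a map $M\to\Omega^dM$, and if $\epsilon=1$ as a map $\Omega^dM\to M$. Its Carlson module $C=L_\zeta$ lies in $\pA$, and fits in an exact sequence
\begin{equation}\label{carlson}
0\to\Omega^{d+1}M\to C\to M\to 0\qquad\text{or}\qquad 0\to\Omega M\to C\to\Omega^dM\to 0,
\end{equation}
respectively.

\begin{thm}\label{reduce}
The module $C$ is not projective, $\tExt^n(M,C)=0$ for all but finitely many $n\in\mathbb Z$, and the dimensions of the modules $\Omega^nC$, $n\ge 0$, are bounded.
\end{thm}

\begin{proof}
In $\Dsg$, the object $C$ is a shift of the cone of $\zeta:M\to M[\epsilon d]$. We have seen that $\zeta$ cannot be an isomorphism, so $C$ is not projective.

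The map $\tExt^{\epsilon n}(M,M)\to\tExt^{\epsilon(n+d)}(M,M)$ induced by $\zeta$ is bijective for $n\gg 0$ by Lemma \ref{parameter}, and for $n\ll 0$ by (\ref{vanish}). The long exact sequence shows that $\tExt^n(M,C)=0$ for $|n|\gg 0$. By (\ref{carlson}) there is then an integer $m'\ge 1$ such that $\tExt^n(C,C)=0$ whenever $|n|\ge m'$.

Suppose that $b_{n+2}(C)>b_n(C)$ for infinitely many $n$. For any $l$, choose such integers $1\le n_1<\dots<n_l$ with consecutive differences at least $m'$, and put
$$X=\bigoplus_{j=1}^l\Omega^{n_j-1}C.$$
There are no non-zero stable maps between distinct summands, so $e(X)=l\,e(C)$. By Theorem \ref{growth},
$$l\le b_3(X)-b_1(X)\le c\sqrt{l\,e(C)},$$
which is false for large $l$. Thus $b_{n+2}(C)\le b_n(C)$ for all large $n$. So the Betti numbers of $C$ are bounded, and hence so are the dimensions of its syzygies.
\end{proof}

\section{The Homological Conjectures}

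We begin with the Auslander--Reiten conjecture. The Carlson module $C$ may have self-extensions even when $M$ has none, so that Voigt's lemma does not apply to it. The following lemma, which holds for any $A$, serves as a substitute.

\begin{lemma}\label{open}
Suppose that $\Ext^1(Y,Y)=\Ext^1(Z,Z)=\Ext^1(Y,Z)=0$, and let $D=\dim Y+\dim Z$. The modules which have a submodule isomorphic to $Y$, with quotient isomorphic to $Z$, form an open subset of $\Rep_D(A)$.
\end{lemma}

\begin{proof}
Give $\Rep_D(A)$ its natural scheme structure. Let $\mathcal G$ be the scheme of pairs $(X,U)$, where $X\in\Rep_D(A)$ and $U$ is a submodule of $X$ of dimension $\dim Y$. By Voigt's lemma, the pairs with $U\cong Y$ and $X/U\cong Z$ form an open subscheme $\mathcal G^\circ$. Since smooth morphisms are open, it suffices to show that $\mathcal G^\circ\to\Rep_D(A)$ is smooth.

We check the infinitesimal criterion. Let $\Lambda'\to\Lambda$ be a surjection of finite dimensional commutative local $k$-algebras with one-dimensional kernel $k\delta$. Let $(X,U)$ be a $\Lambda$-point of $\mathcal G^\circ$, and let $X'$ be a lift of $X$ to $\Lambda'$. Lift $U$ to a $\Lambda'$-direct summand $U'$ of $X'$. For $a\in A$, the map $U'\to X'/U'$ induced by $a$ takes values in $\delta(X'/U')\cong Z$. This defines a derivation $A\to\Hom_k(Y,Z)$, and changing $U'$ alters it by an arbitrary inner derivation. Since $\Ext^1(Y,Z)=0$, we can choose $U'$ to be a submodule.
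\end{proof}

\begin{thm}\label{AR}
Let $A$ be tame. If $\Ext^n(M,M\oplus A)=0$ for all $n\ge 1$, then $M$ is projective.
\end{thm}

\begin{proof}
Suppose not. Then (\ref{vanish}) holds with $\epsilon=-1$ and $m=1$. Let $C$ be as in Theorem \ref{reduce}, and put $Y_n=\Omega^{n+d+1}M$ and $Z_n=\Omega^nM$. The horseshoe lemma applied to (\ref{carlson}) gives exact sequences
$$0\to Y_n\to\Omega^nC\oplus Q_n\to Z_n\to 0,$$
with $Q_n$ projective. By (\ref{tate}), the spaces $\Ext^1(Y_n,Y_n)$ and $\Ext^1(Z_n,Z_n)$ are isomorphic to $\Ext^1(M,M)$, while $\Ext^1(Y_n,Z_n)\cong\Ext^{d+2}(M,M)$. All three vanish.

Let $\mathcal U_n$ be the set of modules $X$, of the same dimension as $\Omega^nC$, such that $X\oplus Q_n$ has a submodule isomorphic to $Y_n$ with quotient isomorphic to $Z_n$. The map $X\mapsto X\oplus Q_n$ is a morphism of module varieties, so $\mathcal U_n$ is an open neighborhood of $\Omega^nC$ by Lemma \ref{open}.

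By Theorem \ref{reduce}, infinitely many of the modules $\Omega^nC$ lie in a single irreducible component of a single variety $\Rep_D(A)$. Choose two of them, with indices $n$ and $n'>n+d+1$. Then there is a module $X\in\mathcal U_n\cap\mathcal U_{n'}$.

In $\Dsg$, the object $X$ is an extension of $Z_{n'}$ by $Y_{n'}$, and also an extension of $Z_n$ by $Y_n$. For $u>v$ we have
$$\tExt^0(\Omega^uM,\Omega^vM)\cong\Ext^{u-v}(M,M)=0.$$
So there are no non-zero maps from $Y_{n'}\oplus Z_{n'}$ to $Y_n\oplus Z_n$, and it follows that $\tExt^0(X,X)=0$. Thus $X$ is zero in $\Dsg$, and $Z_n\cong Y_n[1]$. This says that $M\cong M[-d]$, which contradicts (\ref{vanish}).
\end{proof}

\begin{cor}
Both of Tachikawa's conjectures hold for a tame algebra $A$.
\begin{enumerate}
\item If $\Ext^n(\Hom_k(A,k),A)=0$ for all $n\ge 1$, then $A$ is self-injective.
\item If $A$ is self-injective and $\Ext^n(M,M)=0$ for all $n\ge 1$, then $M$ is projective.
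\end{enumerate}
\end{cor}

The strong Nakayama conjecture comes from the other choice of sign in (\ref{vanish}).

\begin{thm}\label{SN}
Let $A$ be tame. If $\Ext^n(M,A)=0$ for all $n\ge 0$, then $M=0$.
\end{thm}

\begin{proof}
Suppose that $M\ne 0$, and write $X^*=\Hom(X,A)$. As $M^*=0$, the module $M$ is not projective. Also $\Hom(M,\Omega^nM)=0$ for $n\ge 1$, since $\Omega^nM$ embeds in a projective module. So (\ref{vanish}) holds with $\epsilon=1$. Let $C$ be as in Theorem \ref{reduce}, and put $C_n=\Omega^nC$.

The functor $(-)^*$ is exact on short exact sequences of modules in $\pA$. Hence the class of those $X\in\pA$ for which the right module $X^*$ has finite projective dimension is closed under syzygies and extensions. It contains $M$, and so by (\ref{carlson}) it contains every $C_n$. The dimensions of the modules $C_n^*$ are bounded, so by Lemma \ref{bounded} their projective dimensions are bounded. The exact sequences
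$$0\to C_n^*\to P_n(C)^*\to C_{n+1}^*\to 0$$
show that $C_n^*$ is an $i$-th syzygy of $C_{n+i}^*$, up to projective summands, for every $i$. So each $C_n^*$ is projective, and these sequences split.

Dualizing again, the map $P_1(C)\to C_1^{**}$ is a split epimorphism onto a projective module, and it factors through $C_1$. Thus $C_1^{**}$ is a projective summand of $C_1$. Since $C\in\pA$ is not projective, $C_1$ is a non-zero submodule of a projective module, and so $C_1^{**}\ne 0$. But the syzygy of a module in $\pA$ has no non-zero projective summand.
\end{proof}

\begin{cor}
If $A$ is tame, then every indecomposable injective module is a summand of some term of the minimal injective resolution of $A$. In particular, a tame algebra of infinite dominant dimension is self-injective.
\end{cor}

\begin{proof}
The multiplicity of the injective hull of a simple module $S$ in the $n$-th term is $\ext^n(S,A)$, so Theorem \ref{SN} gives the first statement. If the dominant dimension is infinite then every term is projective, and hence so is every injective module.
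\end{proof}

\begin{thm}\label{GS}
Let $A$ be tame. Then $A$ has finite injective dimension as a left module if and only if it does as a right module.
\end{thm}

\begin{proof}
Since $A^{op}$ is tame, it is enough to prove one implication. Suppose that the left module $A$ has injective dimension $g<\infty$, and put $M=\Omega^g\Hom_k(A,k)$. Then $M\in\pA$, and we must show that $M$ is projective.

As projective modules have finite injective dimension, the modules of finite injective dimension are closed under syzygies and extensions. So $M$ is one of them, and (\ref{vanish}) holds with $\epsilon=-1$. If $M$ is not projective, let $C$ be as in Theorem \ref{reduce}. The modules $\Omega^nC$ have finite injective dimension and bounded dimension. By Lemma \ref{bounded}, their injective dimensions are all less than some $N\ge 1$. But then (\ref{tate}) gives
$$\sEnd(C)\cong\Ext^N(C,\Omega^NC)=0,$$
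whereas $C$ is not projective.
\end{proof}

For self-injective algebras, vanishing in large degrees is often enough in Theorem \ref{AR}. Let $\nu$ be the Nakayama functor, so that the Auslander--Reiten translate is $\tau\cong\Omega^2\nu$. We use Crawley-Boevey's theorem \cite[Theorem D]{CB} that, over a tame algebra, $\tau X\cong X$ for all but finitely many indecomposable modules $X$ of each dimension.

\begin{prop}\label{eventual}
Let $A$ be tame and self-injective, and suppose that $\nu^tM\cong M$ for some $t\ge 1$. If $\Ext^n(M,M)=0$ for all large $n$, then $M$ is projective. This applies to every simple module, and to every module if $A$ is symmetric.
\end{prop}

\begin{proof}
Suppose that $M$ is not projective, and let $C$ be as in Theorem \ref{reduce}. Since $\nu$ preserves length, the modules $\tau^nC$, $n\ge 0$, have bounded dimension. By Crawley-Boevey's theorem, each non-projective indecomposable summand of $C$ is $\tau$-periodic. Replacing $t$ by a multiple, we may assume that $\tau^tC\cong C$ in the stable category. Then
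$$\tExt^n(M,C)\cong\tExt^n(\nu^tM,\nu^t\Omega^{2t}C)\cong\tExt^{n-2t}(M,C)$$
for all $n\in\mathbb Z$. Only finitely many of these spaces are non-zero, so they all vanish. By (\ref{carlson}) we get $\sEnd(C)=0$, a contradiction.
\end{proof}

\begin{ex}
The hypothesis on $\nu$ cannot be dropped, as an example of R. Schulz \cite{Schu} shows. Let $A=k\langle x,y\rangle/(x^2,y^2,xy+qyx)$, where $q\in k^\times$ is not a root of unity. This algebra is tame and self-injective. The module $M=A/A(x+y)$ has $\Ext^n(M,M)=0$ for all $n\ge 2$, while $\Ext^1(M,M)\ne 0$.
\end{ex}

\begin{remark}
We have not shown that tame algebras have finite finitistic dimension. Lemma \ref{cover} and Theorem \ref{ineq}(2) require the vanishing of $\Ext^1(-,A)$, which need not hold for the syzygies of a module of finite projective dimension.
\end{remark}

\end{document}
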